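# On optimality of Stein's isotonized covariance estimator

Claude

*Autonomous unpublished manuscript*

## Abstract

Stein's covariance estimator of 1975 keeps the sample eigenvectors, shrinks the sample eigenvalues by an explicit formula, and repairs the result by an isotonizing algorithm. It has served as a benchmark for fifty years, but its reputation rests mainly on simulations. We give a finite sample risk bound for it. For Gaussian data with $p\le\gamma n$, $\gamma<1$, its risk under Stein's loss exceeds that of the best orthogonally equivariant estimator, an oracle that knows the population eigenvalues, by at most $C(\log n)^2\sqrt{p\nu/n}$. Here $\nu\le p$ is the number of dyadic scales occupied by the population spectrum, and no assumption is placed on the covariance matrix. It follows that the estimator is asymptotically optimal uniformly over all covariance matrices and is adaptively minimax over orthogonally invariant classes. It also dominates the sample covariance matrix once $p\ge Cn^{3/4}\log n$. The proof treats the estimator as a weighted combination of nested eigenspaces and adapts the summation-by-parts argument of Peng, Li and Yang for Mallows model averaging.

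## 1 Introduction

When the dimension is comparable to the sample size, the eigenvalues of a sample covariance matrix are far more dispersed than those of the population. Stein (1975, 1986) proposed to correct them by minimizing an unbiased estimate of the risk with its derivative terms dropped. The resulting values can be negative or out of order, so he pooled neighboring values until both defects disappear. Simulations show large gains over the sample covariance matrix (Lin and Perlman, 1985; Naul, Rajaratnam and Vincenzi, 2016).

Theory has not kept pace. The formula contains reciprocals of eigenvalue gaps, which have infinite variance, and the pooled blocks depend on the data through these terms. The modern theory of nonlinear shrinkage therefore replaces Stein's formula by regularized versions (Ledoit and Wolf, 2018, 2022). To our knowledge, two basic questions about the original estimator have remained open. Does it attain the best risk available to an equivariant estimator in high dimension? Does it even improve on the sample covariance matrix at every population covariance matrix?

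Our approach comes from model averaging. Peng, Li and Yang (2023) observed that averaging nested models amounts to choosing a monotone sequence of cumulative weights. Summation by parts then reduces the effect of data-driven weights to a maximum of nested partial sums of the noise, and that maximum costs only logarithmic factors. We show that Stein's estimator and the equivariant oracle are both combinations of nested sample eigenspaces, so the same reduction applies. The main new work is the maximal inequality, since the noise is now generated by the eigenvalue gaps themselves.

This paper makes three contributions. (1) We bound the excess risk of Stein's estimator over the oracle for every covariance matrix. For a bounded condition number the excess is $O(\log^2 n)$, while the oracle risk is typically of order $p$. (2) We deduce asymptotic optimality and minimax adaptivity, with no limiting spectrum, regularity condition or tuning parameter. (3) We prove that the estimator dominates the sample covariance matrix in high dimension.

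Section 2 sets up the problem and Section 3 reviews the existing theories. Section 4 gives the risk bound and asymptotic optimality. Section 5 treats minimaxity and dominance, and Section 6 concludes. All proofs are in the Appendix.

## 2 Problem setup

### 2.1 Setup and notation

Let $X$ be an $n\times p$ matrix with independent $N(0,\Sigma)$ rows, where $\Sigma$ is positive definite with eigenvalues $\lambda_1\ge\dots\ge\lambda_p$. Write
$$W=X^\top X=\sum_{i=1}^p l_iu_iu_i^\top,\qquad l_1>\dots>l_p>0 .$$
Estimators are functions of the sufficient statistic $W$. Their risk under Stein's loss is
$$R(\hat\Sigma,\Sigma)=\mathbb E\big[\operatorname{tr}(\hat\Sigma\Sigma^{-1})-\log\det(\hat\Sigma\Sigma^{-1})-p\big].$$
Throughout, $\gamma\in(0,1)$ is fixed, $p\le\gamma n$, and $n$ exceeds a constant depending on $\gamma$. The positive constants $c,C$ depend only on $\gamma$ and may change from line to line.

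Stein's raw estimate of the $i$-th eigenvalue is $l_i/\alpha_i$, where
$$\alpha_i=n-p+1+2l_i\sum_{j\ne i}\frac1{l_i-l_j}.$$
His algorithm, as described by Lin and Perlman (1985), merges runs of consecutive indices by adding their $l_i$ and their $\alpha_i$. It first merges each run whose $\alpha$-sum is not positive with the preceding run. It then merges adjacent runs whose ratios $\sum l_i/\sum\alpha_i$ are out of order. Each index finally receives the ratio of its run. Define
$$\hat\theta=\arg\min_{\theta_1\le\dots\le\theta_p}\sum_{i=1}^p l_i\Big(\frac{\alpha_i}{l_i}-\theta_i\Big)^2,\qquad \hat\Sigma_S=\sum_{i=1}^p\hat\theta_i^{-1}u_iu_i^\top. \tag{2.1}$$

**Proposition 1.** *Stein's algorithm returns $\hat\Sigma_S$. For every $l_1>\dots>l_p>0$ and every $i$, we have $cn\le l_i\hat\theta_i\le Cn$.*

### 2.2 Definitions of optimality

An estimator is *equivariant* if $\hat\Sigma(OWO^\top)=O\hat\Sigma(W)O^\top$ for all orthogonal $O$. This class contains every eigenvalue shrinkage rule. Let $R^*(\Sigma)$ be the infimum of $R(\hat\Sigma,\Sigma)$ over the class. The minimizer depends on the eigenvalues of $\Sigma$, so $R^*$ is an oracle risk.

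**Definition 1.** An estimator is *uniformly asymptotically optimal* if $\sup_\Sigma p^{-1}[R(\hat\Sigma,\Sigma)-R^*(\Sigma)]\to0$, where the supremum is over all positive definite matrices.

**Definition 2.** An estimator is *ratio optimal* along a sequence $\Sigma_n$ if $R(\hat\Sigma,\Sigma_n)\le[1+o(1)]R^*(\Sigma_n)$.

We study three questions.

**Q1.** Is $\hat\Sigma_S$ optimal in these two senses?

**Q2.** Is it asymptotically minimax over classes of matrices that it does not know?

**Q3.** Does it dominate $W/n$?

### 2.3 Reparameterization of the Wishart model

Put $x_i=\log l_i$ and $d_{ij}=x_i-x_j$. Then $\alpha_i=n+\sum_{j\ne i}\coth(d_{ij}/2)$, so for any weights $w$,
$$\sum_iw_i\alpha_i=n\sum_iw_i+\sum_{i<j}(w_i-w_j)\coth(d_{ij}/2). \tag{2.2}$$
Define
$$\Omega_{ij}=u_i^\top\Sigma^{-1}u_j,\qquad \omega_i=\mathbb E[\Omega_{ii}\mid l],\qquad \beta_i=l_i\omega_i .$$

By the Wishart eigenvalue formula (Muirhead, 1982, Theorems 3.2.17–3.2.18), the density of $x$ on $\{x_1>\dots>x_p\}$ is
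$$q(x)\propto\exp\Big\{\frac n2\sum_ix_i+\sum_{i<j}\Lambda(d_{ij})+\psi(l)\Big\}, \tag{2.3}$$
where
$$\Lambda(d)=\log|\sinh(d/2)|,\qquad \psi(l)=\log\int\exp\Big(-\frac12\sum_il_i\Omega_{ii}\Big)dU$$
and $dU$ is Haar measure. Given $l$, the eigenvector matrix has Haar density proportional to the last integrand. The function $\psi$ is convex in $l$, and $\partial\psi/\partial l_i=-\omega_i/2$. Thus $\alpha_i-\beta_i=2\,\partial\log q/\partial x_i$ plays the role of the noise.

**Proposition 2.** *Let $h(r)=r-1-\log r$.*

*(i) The risk $R^*(\Sigma)$ is attained by $\sum_i\omega_i^{-1}u_iu_i^\top$, and*
$$R(\hat\Sigma_S,\Sigma)-R^*(\Sigma)=\mathbb E\sum_ih(\omega_i/\hat\theta_i).$$

*(ii) We have $\omega_j-\omega_i=(l_i-l_j)\,\mathbb E[\Omega_{ij}^2\mid l]$. In particular, $\omega_1\le\dots\le\omega_p$.*

*(iii) Every estimator, equivariant or not, satisfies $\sup_OR(\hat\Sigma,O\Sigma O^\top)\ge R^*(\Sigma)$.*

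Let $P_k=\sum_{i\ge k}u_iu_i^\top$ and $\theta_0=0$. For a positive nondecreasing $\theta$,
$$\sum_i\theta_iu_iu_i^\top=\sum_k(\theta_k-\theta_{k-1})P_k$$
is a nonnegative combination of nested projections. By (ii), the inverse of the oracle has this form, as does $\hat\Sigma_S^{-1}$. Restricting attention to nested combinations therefore loses nothing.

## 3 Revisiting the existing theories on eigenvalue shrinkage

### 3.1 Finite sample comparisons

James and Stein (1961) found a minimax estimator with constant risk that dominates $W/n$. Dey and Srinivasan (1985) gave equivariant improvements. Sheena and Takemura (1992) showed that estimators violating the eigenvalue order can be improved. Haff (1991) derived an order-constrained relative of Stein's estimator from a variational principle, and Rajaratnam and Vincenzi (2016) analyzed the unbiased risk estimate of Stein's formula. These results do not compare the isotonized estimator with $R^*$.

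### 3.2 Restriction of the population spectrum

Building on Ledoit and Péché (2011), Ledoit and Wolf (2018, 2022) constructed estimators that minimize the limit of the loss divided by $p$. Their theory assumes a bounded population spectrum with a limiting distribution. Latimer and Robinson (2023) and Ding, Li and Yang (2024) obtained finer approximations of the oracle shrinkers under regularity conditions on the spectrum. Donoho, Gavish and Johnstone (2018) found the optimal shrinkers for a fixed number of spikes.

Several of these works allow non-Gaussian data or $p>n$, which we do not. None of them treats Stein's isotonized estimator, and none is uniform over all $\Sigma$. Uniformity is essential for Q3, since dominance is a statement about every covariance matrix.

## 4 Optimality of Stein's estimator

### 4.1 A risk bound

Let $\nu(\Sigma)$ be the number of intervals $[2^k,2^{k+1})$, $k\in\mathbb Z$, that contain an eigenvalue of $\Sigma$. Then
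$$\nu(\Sigma)\le\min\{p,\;2+\log_2(\lambda_1/\lambda_p)\}.$$

**Theorem 1.** *For every positive definite $\Sigma$,*
$$R(\hat\Sigma_S,\Sigma)\le R^*(\Sigma)+C(\log n)^2\sqrt{\frac{p\,\nu(\Sigma)}n}. \tag{4.1}$$

The leading constant is one. Hence, up to the remainder, no equivariant rule can outperform Stein's estimator at any $\Sigma$, however that rule is tuned.

The reason is that a small gap $l_k-l_{k+1}$ creates an *upward* spike in the partial sum $\sum_{i\le k}\alpha_i$. Isotonization takes the greatest convex minorant of the partial sums, which ignores upward spikes. We show that the minorant stays close to the oracle's partial sums, and summation by parts converts this into (4.1).

### 4.2 Asymptotic optimality

Let $V(\Sigma)=\sum_j(\lambda_j^{-1}-p^{-1}\operatorname{tr}\Sigma^{-1})^2$ measure the departure from sphericity.

**Theorem 2.** *(i) Stein's estimator is uniformly asymptotically optimal, with*
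$$\sup_\Sigma\frac{R(\hat\Sigma_S,\Sigma)-R^*(\Sigma)}p\le\frac{C(\log n)^2}{\sqrt n}.$$

*(ii) If the eigenvalues of $\Sigma$ lie in $[1/M,M]$, then $R^*(\Sigma)\ge c_M(p/n)V(\Sigma)$, where $c_M>0$ depends only on $M$. For such matrices, $\hat\Sigma_S$ is ratio optimal whenever $V(\Sigma)\sqrt{p/n}/(\log n)^2\to\infty$.*

Theorem 2 answers Q1. In the following examples, $p\asymp n$.

**Example 1** (Bounded spectrum). Suppose the eigenvalues lie in $[1/M,M]$ and $V(\Sigma)\asymp p$, as happens under a nondegenerate limiting spectrum. Then $R(\hat\Sigma_S,\Sigma)/R^*(\Sigma)=1+O(\log^2n/n)$. No condition on edges, gaps or multiplicities is needed.

**Example 2** (Growing number of spikes). Suppose $r\le p/2$ eigenvalues lie in $[1+\delta,M]$ and the rest equal one. Then $V(\Sigma)\asymp r$, and ratio optimality holds once $r/(\log n)^2\to\infty$. For $r=o(p)$, an excess risk bound of order $o(p)$ would not give this conclusion.

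**Example 3** (Decaying eigenvalues). If $\lambda_j=j^{-a}$, the excess risk is $O(\log^{5/2}n)$. If $\lambda_j=e^{-aj}$, it is $O(\sqrt n\log^2n)$. The condition number diverges in both cases.

## 5 Minimax adaptivity and dominance

Call a class $\mathcal C$ of positive definite matrices *invariant* if it is closed under $\Sigma\mapsto O\Sigma O^\top$. Any class defined by constraints on the eigenvalues is invariant. Let $R_M(\mathcal C)$ be its minimax risk over all estimators, and put $\nu(\mathcal C)=\sup_{\Sigma\in\mathcal C}\nu(\Sigma)$.

**Theorem 3.** *For every invariant class $\mathcal C$,*
$$\sup_{\Sigma\in\mathcal C}R(\hat\Sigma_S,\Sigma)\le R_M(\mathcal C)+C(\log n)^2\sqrt{p\,\nu(\mathcal C)/n}.$$

Thus one estimator attains the exact asymptotic minimax constant on every invariant class whose minimax risk dominates the remainder. This answers Q2.

**Theorem 4.** *For every positive definite $\Sigma$,*
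$$R(\hat\Sigma_S,\Sigma)\le R(W/n,\Sigma)-\frac{p(p^2-1)}{6n^2}+\frac{Cp(\log n)^2}{\sqrt n}.$$
*Consequently, there is a constant $C'=C'(\gamma)$ such that, whenever $C'n^{3/4}\log n\le p\le\gamma n$, Stein's estimator has strictly smaller risk than $W/n$ at every $\Sigma$.*

This answers Q3 in high dimension, and in particular for all large $n$ when $p/n$ converges to a limit in $(0,1)$.

## 6 Conclusion

Stein's estimator, without smoothing or tuning, attains the equivariant oracle risk up to the remainder in (4.1). The isotonizing step accounts for this, since the oracle is itself ordered and pooling discards the large errors of the raw formula.

Some questions remain. Our proof uses the Gaussian likelihood and the condition $p\le\gamma n$. For a fixed number of bounded spikes the oracle risk is bounded, and (4.1) is too weak to give ratio optimality. We have not proved dominance when $p$ is below the order $n^{3/4}\log n$, and we do not claim that the logarithmic factor is sharp.

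# Appendix

## A Proofs of the results in Section 2

Write $\hat\alpha_i=l_i\hat\theta_i$, $A_k=\sum_{i\le k}\alpha_i$ and $\hat A_k=\sum_{i\le k}\hat\alpha_i$. Call $k$ a *knot* if $k\in\{0,p\}$ or $\hat\theta_k<\hat\theta_{k+1}$. A *block* is a set $\{a+1,\dots,b\}$ with $a,b$ consecutive knots. The convex minorant characterization of isotonic regression (Robertson, Wright and Dykstra, 1988, Chapter 1) states that
$$\hat A_k\le A_k\ \text{ for all }k,\qquad\text{with equality at the knots.} \tag{A.1}$$

### A.1 Technical lemma

**Lemma 1.** *Let $K=n-p$ and $0=z_1<\dots<z_N$ with $N\le p$. There are weights $1=w_1\ge\dots\ge w_N\ge0$, vanishing whenever $z_j>480p/K$, such that*
$$\sum_{i<j}\frac{2(w_i-w_j)}{z_j-z_i}\le\frac K2\sum_iw_i.$$

*Proof.* Put $a=240\sqrt p/K$, and let $m$ minimize $z_m-a\sqrt m$. Then $z_m\le a\sqrt m$, and $z_j-z_m\ge a(\sqrt j-\sqrt m)$ for all $j$.

Let $w_j=w(z_j)$, where $w$ equals one up to $z_m$ and decreases linearly to zero at $z_m+a\sqrt m\le480p/K$. Then $\sum_iw_i\ge m$, and $w_i>0$ implies $i<4m$.

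Fix $i$ with $w_i>0$. Each term with $j\le9m$ is at most $2/(a\sqrt m)$. For $j>9m$ we have $z_j-z_i\ge a(\sqrt j-2\sqrt m)\ge a\sqrt j/3$. The double sum is therefore at most
$$4m\,\frac{18\sqrt m+12\sqrt p}{a}\le \frac{mK}2. \qquad\square$$

### A.2 Proof of Proposition 1

Let $b$ be the last index of a block. Apply Lemma 1 to the distances $x_j-x_b$, $j\le b$, and put $w_j=0$ for $j>b$. The weights are nondecreasing on $\{1,\dots,b\}$, so summation by parts and (A.1) give
$$\sum_jw_j\alpha_j\le\sum_jw_j\hat\alpha_j\le\hat\theta_b\sum_jw_jl_j.$$

In (2.2), the pairs with $j>b$ contribute nonnegative terms. For the other pairs use $\coth(d/2)\le1+2/d$ and $\sum_{i<j}|w_i-w_j|\le p\sum_iw_i$. This yields
$$\sum_jw_j\alpha_j\ge(n-p-K/2)\sum_jw_j=\frac K2\sum_jw_j.$$
Hence $\hat\theta_bl_b\ge(K/2)e^{-480p/K}\ge cn$. The lower bound extends to the whole block, on which $l_i\ge l_b$.

Next let $a$ be the first index of a block. Apply Lemma 1 to $x_a-x_j$, $j\ge a$, and put $w_j=0$ for $j<a$. The same steps, with the signs reversed, give
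$$\hat\theta_a\sum_jw_jl_j\le\sum_jw_j\hat\alpha_j\le\sum_jw_j\alpha_j\le(n+p+K/2)\sum_jw_j.$$
Thus $\hat\theta_al_a\le2ne^{480p/K}\le Cn$, and this also extends to the block.

Finally, if $k$ is a knot and $b>k$, then $A_b-A_k\ge\hat A_b-\hat A_k>0$. A run with nonpositive $\alpha$-sum therefore cannot start just after a knot, and the first stage of Stein's algorithm never merges across a knot. The second stage is the pool-adjacent-violators algorithm applied to the resulting runs, so it returns (2.1). $\square$

### A.3 Proof of Proposition 2

(i)Ov orthogonal matrices that flip the signs of eigenvectors, equivariance forces $\hat\Sigma=\sum_i\phi_i(l)u_iu_i^\top$. The risk of this estimator is
$$\mathbb E\sum_i(\phi_i\omega_i-\log\phi_i)+\log\det\Sigma-p.$$
It is minimized by $\phi_i=1/\omega_i$, and subtraction gives the stated formula.

(ii) Rotate $(u_i,u_j)$ in their plane. The derivatives of $\Omega_{ii},\Omega_{jj},\Omega_{ij}$ in the angle are $2\Omega_{ij}$, $-2\Omega_{ij}$ and $\Omega_{jj}-\Omega_{ii}$. The derivative of the conditional log density of the eigenvectors is $-(l_i-l_j)\Omega_{ij}$. Invariance of Haar measure gives
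$$\mathbb E[\Omega_{jj}-\Omega_{ii}-(l_i-l_j)\Omega_{ij}^2\mid l]=0.$$

(iii) We may assume that the supremum is finite. The estimator $\int O^\top\hat\Sigma(OWO^\top)O\,dO$ is equivariant. By convexity of the loss, its risk at $\Sigma$ is at most $\int R(\hat\Sigma,O\Sigma O^\top)\,dO$. $\square$

## B Proof of Theorem 1

### B.1 Notations

Put $L=\log n$ and $y_j=\log(n\lambda_j)$. For an integer $\tau$, define
$$m_\tau=1+\sum_{j}e^{-|\tau-y_j|/8},\qquad D_\tau=\sqrt{nm_\tau},\qquad \eta_\tau=L/D_\tau .$$
Then $m_\tau\le D_\tau$ and $\sqrt n\le D_\tau\le n$, so $\eta_\tau\le L/\sqrt n$ is small.

By Proposition 1, there is a constant $C_1$ such that the values $x_i$ within any block differ by at most $C_1-2$. Let $s_-$ and $s_+$ be the extreme eigenvalues of $H=\Sigma^{-1/2}W\Sigma^{-1/2}$. Since $s_-\Sigma\preceq W\preceq s_+\Sigma$,
$$s_-\le l_i/\lambda_i\le s_+,\qquad s_-\le l_i\Omega_{ii}\le s_+. \tag{B.1}$$

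### B.2 Technical lemmas

**Lemma 2.** *There is a constant $C_0$ such that, with probability at least $1-Ce^{-cn}$, we have $s_+\le9n$, and for all $i$, $|x_i-y_i|\le C_0$ and $cn\le\beta_i\le10n$.*

*Proof.* By Davidson and Szarek (2001, Theorem II.13), each of the events $\sqrt{s_+}>\sqrt n+\sqrt p+t$ and $\sqrt{s_-}<\sqrt n-\sqrt p-t$ has probability at most $e^{-t^2/2}$. With (B.1), this proves the first two claims.

For a small constant $c_0$, (B.1) also gives
$$c_0n\,\mathbb P(s_-\ge c_0n\mid l)\le\beta_i\le9n+\mathbb E[(s_+-9n)_+\mid l].$$
Markov's inequality, applied to $\mathbb P(s_-<c_0n\mid l)$ and to the last conditional expectation, completes the proof. $\square$

Call $\tau$ *active* if $|\tau-y_j|\le C_0+1$ for some $j$. There are at most $C\nu(\Sigma)$ active integers, and
$$\sum_{\tau\text{ active}}m_\tau\le Cp. \tag{B.2}$$

**Lemma 3.** *With probability at least $1-n^{-20}$, the following holds for all active $\tau$ and all $|t-\tau|\le C_1+3$: at most $CL$ of the $x_i$ satisfy $|x_i-t|\le\eta_\tau$.*

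*Proof.* Write $\eta=\eta_\tau$. It suffices to treat $t$ on a grid of spacing $\eta$, which gives at most $Cn^2$ pairs $(\tau,t)$. By invariance, take $\Sigma$ diagonal, so that the columns of $X$ are $\sqrt{\lambda_j}\,\xi_j$ with independent $\xi_j\sim N(0,I_n)$.

Let $N$ be the count in question. Put $E=e^t$, $z=E(1+\mathrm i\eta)$ and $G=(W-z)^{-1}$. Every $l$ with $|\log l-t|\le\eta$ satisfies $\operatorname{Im}(l-z)^{-1}\ge1/(5\eta E)$.

Let $X_{(j)}$ be $X$ without column $j$, and let $\Pi_j$ be the spectral projection of $X_{(j)}X_{(j)}^\top$ on $[e^{t-\eta},e^{t+\eta}]$. It is independent of $\xi_j$, and its rank is at least $N-1$ by interlacing. The Schur complement formula gives
$$|G_{jj}|^{-1}=|z|\,\big|1+\lambda_j\xi_j^\top(X_{(j)}X_{(j)}^\top-z)^{-1}\xi_j\big|\ge\frac{\lambda_j\|\Pi_j\xi_j\|^2}{5\eta}.$$
Recall that $\mathbb P(\chi^2_k\le k/2)\le e^{-k/16}$. Outside an event of probability $n^{-24}$, therefore, either $N\le400L+1$ or
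$$|G_{jj}|\le\frac{20\eta}{\lambda_jN}\quad\text{for all }j.$$

Consider the second case, and assume $s_+\le9n$. Each counted eigenvector satisfies $\sum_ju_i(j)^2/\lambda_j=\Omega_{ii}\le10n/E$ by (B.1). At least half of its squared norm thus lies on $\mathcal J=\{j:\lambda_j\ge E/(20n)\}$. Consequently,
$$\frac N{10\eta E}\le\sum_{j\in\mathcal J}\operatorname{Im}G_{jj}\le\frac{20\eta}N\sum_{j\in\mathcal J}\frac1{\lambda_j}.$$
This gives $N^2\le200\eta^2n\sum_{j\in\mathcal J}e^{t-y_j}\le C\eta^2nm_\tau=CL^2$. A union bound finishes the proof. $\square$

**Lemma 4.** *Let $v_1,\dots,v_p$ be nonrandom Lipschitz functions with $|v_i'|\le1/2$. Suppose the map $T:(x_i)\mapsto(x_i+v_i(x_i))$ preserves $\{x_1>\dots>x_p\}$. Write $v_i$ and $v_i'$ for their values at $x_i$. With probability at least $1-n^{-30}$,*
$$\frac n2\sum_iv_i-\frac12\sum_i\beta_i(e^{v_i}-1)+\sum_{i<j}\big[\Lambda(d_{ij}+v_i-v_j)-\Lambda(d_{ij})\big]+\sum_i\log(1+v_i')\le30L. \tag{B.3}$$

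*Proof.* The map $T$ is injective, so a change of variables gives
$$\mathbb E\Big[\frac{q(Tx)}{q(x)}\prod_i(1+v_i')\Big]\le1.$$
Convexity of $\psi$ gives $\psi((l_ie^{v_i})_i)-\psi(l)\ge-\frac12\sum_i\beta_i(e^{v_i}-1)$. By (2.3), the left side of (B.3) is at most the logarithm of the variable inside the expectation. Apply Markov's inequality. $\square$

For each active $\tau$, write $m,D,\eta$ without subscripts and define
$$f_t(x)=\min\{1,(x-t)_+/\eta\},\qquad \mathcal T=n^{-3}\mathbb Z\cap[\tau-C_1-1,\tau+C_1+1].$$
We apply Lemma 4 to two families of maps, indexed by $t,t'\in\mathcal T$ and $0\le k\le p$:
$$\text{(I)}\quad v_i=\pm\frac\eta2(f_t-f_{t'}),\qquad\qquad\text{(II)}\quad v_i=\frac\eta2\big(\mathbf 1\{i\le k\}-f_t\big).$$
Both preserve the order of the coordinates. Over all active $\tau$ there are at most $Cn^7$ such maps.

Let $\mathcal E$ be the event on which the conclusions of Lemmas 2 and 3 hold and (B.3) holds for all these maps. Then $\mathbb P(\mathcal E^c)\le n^{-10}$. In Sections B.3–B.5 we work on $\mathcal E$ with a fixed active $\tau$.

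For $t\in\mathcal T$, put $\rho_i=\eta+|x_i-t|$ and $\kappa_i=e^{-|x_i-t|/8}$. Lemma 2 gives $\sum_i\kappa_i\le Cm\le CD$. Cutting $[t-1,t+1]$ into cells of length $\eta$ and using Lemma 3, we obtain
$$\sum_i\frac{\kappa_i}{\rho_i}\le CDL,\qquad \sum_i\frac{\kappa_i}{(\rho+\rho_i)^2}\le\frac{CD}\rho\quad(\rho\ge\eta). \tag{B.4}$$
We also use $\Lambda'(d)=\frac12\coth(d/2)$ and $|\Lambda''(d)|\le Ce^{-|d|/2}/d^2$.

### B.3 Upper bounding the smoothed partial sums

Define $e(t)=\sum_if_t(x_i)(\alpha_i-\beta_i)$. We claim that
$$|e(t)-e(t')|\le CL^2D\qquad(t,t'\in\mathcal T). \tag{B.5}$$

Take a map of type (I). Since $|v_i-v_j|\le d_{ij}/2$, Taylor's theorem gives
$$\Lambda(d_{ij}+v_i-v_j)-\Lambda(d_{ij})\ge\frac{v_i-v_j}2\coth\frac{d_{ij}}2-C(v_i-v_j)^2\frac{e^{-d_{ij}/4}}{d_{ij}^2}.$$

If $i<j$ and $f_t(x_i)\ne f_t(x_j)$, then $|x_i-t|+|x_j-t|\le d_{ij}+2\eta$. Also $f_t(x_i)-f_t(x_j)\le2d_{ij}/(\eta+d_{ij})$. Hence, by (B.4),
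$$\sum_{i<j}[f_t(x_i)-f_t(x_j)]^2\frac{e^{-d_{ij}/4}}{d_{ij}^2}\le C\sum_{i,j}\frac{\kappa_i\kappa_j}{(\rho_i+\rho_j)^2}\le CD^2L.$$
The same holds for $t'$. The Taylor remainders therefore sum to at most $C\eta^2D^2L=CL^3$.

At most $Cm$ of the $v_i$ are nonzero, so replacing $e^{v_i}-1$ by $v_i$ in (B.3) costs at most $Cn\eta^2m=CL^2$. At most $CL$ of the $v_i'$ are nonzero, so the Jacobian term is at least $-CL$.

By (2.2), the linear terms add up to $\frac12\sum_iv_i(\alpha_i-\beta_i)$. Thus (B.3) gives $\pm\frac\eta4[e(t)-e(t')]\le CL^3$, which is (B.5).

### B.4 Comparing sharp and smoothed partial sums

Let $|s-\tau|\le C_1$ and $k=\#\{i:x_i\ge s\}$. We show that there is $t\in\mathcal T$ for which $r_i=\mathbf 1\{i\le k\}-f_t(x_i)$ satisfies
$$\sum_ir_i\hat\alpha_i\le1,\qquad \sum_ir_i\beta_i\le1, \tag{B.6}$$
$$\sum_ir_i\alpha_i\ge-CL^2D,\qquad \sum_ir_i\beta_i\ge-CL^2D. \tag{B.7}$$

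*Choice of $t$.* As a function of $t$, the sum $\sum_ir_il_i$ is nonpositive at $s-\eta$ and nonnegative at $s$. Near this interval its Lipschitz constant is at most $Ce^\tau L/\eta\le Ce^\tau n$. Choose $t\in\mathcal T$ nearest to a zero in $[s-\eta,s]$. Then $r_i=0$ unless $|x_i-t|\le2\eta$, and
$$\Big|\sum_ir_il_i\Big|\le Ce^\tau n^{-2},\qquad \Big|\sum_ir_i\Big|\le CL\eta. \tag{B.8}$$
The second bound follows from the first, because $l_ie^{-t}=1+O(\eta)$ at the at most $CL$ indices where $r_i\ne0$.

*Proof of (B.6).* Let $\theta$ be either $\hat\theta$ or $\omega$. Both sequences are positive and nondecreasing. Put $\theta^*=\max\{\theta_i:r_i>0\}$, with $\theta^*=0$ if this set is empty. Then $\theta^*\le Cne^{-\tau}$ by Proposition 1 and Lemma 2. Since $r_i\ge0$ for $i\le k$ and $r_i\le0$ for $i>k$,
$$\sum_ir_il_i\theta_i\le\theta^*\sum_ir_il_i\le C/n\le1.$$

*Distant eigenvalues.* Let $\mathcal N=\{i:|x_i-t|\le4\eta\}$, so $|\mathcal N|\le CL$. Suppose $r_i\ne0$, $j\notin\mathcal N$ and $|\zeta_{ij}-d_{ij}|\le\eta/2$. Then $\zeta_{ij}$ is within $5\eta/2$ of $t-x_j$, and so
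$$\coth(\zeta_{ij}/2)=\coth((t-x_j)/2)+O(\eta\kappa_j/\rho_j^2).$$
By (B.4), $\sum_{j\notin\mathcal N}|\coth((t-x_j)/2)|\le p+CDL$ and $\sum_j\kappa_j/\rho_j^2\le CD/\eta$. Using (B.8) and $n\le D^2$, we get
$$\Big|n\sum_ir_i+\sum_{i:\,r_i\ne0}\ \sum_{j\notin\mathcal N}r_i\coth\frac{\zeta_{ij}}2\Big|\le CL\eta(n+DL)+CLD\le CL^2D. \tag{B.9}$$

*First bound in (B.7).* For $i<j$ in $\mathcal N$ we have $r_i-r_j\ge-d_{ij}/\eta$. These pairs contribute at least $-CL^2/\eta=-CLD$ to (2.2). The remaining terms are covered by (B.9) with $\zeta_{ij}=d_{ij}$.

*Second bound in (B.7).* Use (B.3) for the map of type (II) with this $k$ and $t$, so that $v_i=\eta r_i/2$. We bound its terms as follows.

- For $i<j$ in $\mathcal N$, the new distance is at least $d_{ij}/2$, and $\Lambda(d_{ij}/2)-\Lambda(d_{ij})\ge-1$. These pairs contribute at least $-CL^2$.
- By the mean value theorem and (B.9), the other pairs together with $\frac n2\sum_iv_i$ contribute at least $-C\eta L^2D=-CL^3$.
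- Replacing $e^{v_i}-1$ by $v_i$ costs at most $Cn\eta^2L\le CL^3$.
- The Jacobian term is at least $-CL$.

Hence $-\frac\eta4\sum_ir_i\beta_i\le CL^3$, as required.

### B.5 Summation by parts

Let $I=\{i:\tau\le x_i<\tau+1\}$, and assume that it is nonempty. Fix $t_0\in\mathcal T$ and define
$$F_k=\sum_{i\le k}(\hat\alpha_i-\beta_i)-e(t_0).$$
Let $\{a+1,\dots,b\}$ be any block meeting $I$. By the choice of $C_1$, every $k\in[a,b]$ equals $\#\{i:x_i\ge s\}$ for some $|s-\tau|\le C_1$. Take $t$ and $r$ from Section B.4.

The weights $f_t(x_i)$ are nonnegative and nonincreasing in $i$. Summation by parts and (A.1) give $\sum_if_t(x_i)\hat\alpha_i\le\sum_if_t(x_i)\alpha_i$. By (B.5)–(B.7),
$$F_k\le e(t)-e(t_0)+\sum_ir_i\hat\alpha_i-\sum_ir_i\beta_i\le CL^2D.$$
If $k\in\{a,b\}$, then $\hat A_k=A_k$, and the same three displays give
$$F_k=e(t)-e(t_0)+\sum_ir_i\alpha_i-\sum_ir_i\beta_i\ge-CL^2D.$$

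Inside the block, $\hat\theta$ is constant and $\omega$ is nondecreasing. The increments $F_i-F_{i-1}=l_i(\hat\theta_i-\omega_i)$ thus change sign at most once, from positive to negative. It follows that $F_k\ge\min(F_a,F_b)$, and so
$$|F_k|\le CL^2D\qquad(a\le k\le b). \tag{B.10}$$

Now write $I=\{a'+1,\dots,b'\}$ and $\delta_i=\hat\theta_i-\omega_i$. Summation by parts yields
$$\sum_{i\in I}l_i\delta_i^2=\sum_{i\in I}(F_i-F_{i-1})\delta_i=F_{b'}\delta_{b'}-F_{a'}\delta_{a'+1}-\sum_{k=a'+1}^{b'-1}F_k(\delta_{k+1}-\delta_k).$$
On $I$, both $\hat\theta$ and $\omega$ are monotone with values in $[0,Cne^{-\tau}]$. The supremum and total variation of $\delta$ on $I$ are therefore at most $Cne^{-\tau}$. By (B.10), the last display is at most $CL^2Dne^{-\tau}$.

Since $h(r)\le(r-1)^2/r$ and $\beta_i,\hat\alpha_i\ge cn$,
$$\sum_{i\in I}h(\omega_i/\hat\theta_i)\le\sum_{i\in I}\frac{l_i^2\delta_i^2}{\beta_i\hat\alpha_i}\le\frac{CL^2D}n=CL^2\sqrt{\frac{m_\tau}n}. \tag{B.11}$$

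### B.6 Completing the proof of Theorem 1

On $\mathcal E$, every $x_i$ lies in $[\tau,\tau+1)$ for an active $\tau$. Sum (B.11) over these $\tau$. The Cauchy–Schwarz inequality and (B.2) give
$$\sum_ih(\omega_i/\hat\theta_i)\le CL^2\sqrt{p\,\nu(\Sigma)/n}\qquad\text{on }\mathcal E.$$

For the complement, use $h(r)\le r+1/r$. Proposition 1, (B.1) and Jensen's inequality show that, always,
$$\sum_ih(\omega_i/\hat\theta_i)\le Cp\,\mathbb E[s_+/n+n/s_-\mid l].$$
We have $1/s_-\le\operatorname{tr}H^{-1}$, and each diagonal entry of $H^{-1}$ is an inverse $\chi^2_{n-p+1}$ variable. The right side thus has $L^2$ norm at most $Cn^3$. The event $\mathcal E^c$ contributes at most $Cn^3\,\mathbb P(\mathcal E^c)^{1/2}\le Cn^{-2}$ to the expectation. Proposition 2(i) now gives (4.1). $\square$

## C Proofs of the remaining results

### C.1 Proof of Theorem 2

Part (i) follows from Theorem 1 and $\nu(\Sigma)\le p$.

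For (ii), put $\bar\Omega=\sum_i\omega_iu_iu_i^\top$. Both $\bar\Omega$ and $\Sigma^{-1}$ have spectrum in $[1/M,M]$. The oracle's loss is the sum of $h$ over the eigenvalues of $\bar\Omega^{-1/2}\Sigma^{-1}\bar\Omega^{-1/2}$, so it is at least $c_M\|\Sigma^{-1}-\bar\Omega\|_F^2$.

Let $Q=\mathbb E[\|\Sigma^{-1}-\bar\Omega\|_F^2\mid l]$ and $S=\sum_i(\omega_i-p^{-1}\operatorname{tr}\Sigma^{-1})^2$. Since $\sum_i\omega_i=\operatorname{tr}\Sigma^{-1}$, we have $Q=V(\Sigma)-S$. Keeping only the off-diagonal entries and using Proposition 2(ii),
$$Q\ge\sum_{i\ne j}\frac{|\omega_i-\omega_j|}{|l_i-l_j|}\ge\sum_{i\ne j}\frac{(\omega_i-\omega_j)^2}{Ml_1}=\frac{2pS}{Ml_1}.$$
The event $l_1\le9Mn$ has probability at least $1/2$. On it, the two relations for $Q$ give $Q\ge c_M(p/n)V(\Sigma)$. This proves the lower bound. Ratio optimality follows from Theorem 1, because $\nu(\Sigma)$ is bounded in terms of $M$. $\square$

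### C.2 Proof of Theorem 3

By Proposition 2(iii), $R^*(\Sigma)\le R_M(\mathcal C)$ for every $\Sigma\in\mathcal C$. Take the supremum in (4.1). $\square$

### C.3 Proof of Theorem 4

The triangular estimator of James and Stein (1961) has the constant risk
$$R_{JS}=\sum_{i=1}^p\big[\log(n+p+1-2i)-\mathbb E\log\chi^2_{n-i+1}\big].$$
The risk of $W/n$ is given by the same formula with $\log n$ in place of $\log(n+p+1-2i)$. Pairing $i$ with $p+1-i$, we obtain
$$R(W/n,\Sigma)-R_{JS}=-\frac12\sum_{i=1}^p\log\Big[1-\frac{(p+1-2i)^2}{n^2}\Big]\ge\frac{p(p^2-1)}{6n^2}.$$
Proposition 2(iii) gives $R^*(\Sigma)\le R_{JS}$. Combining this with Theorem 2(i) proves the inequality. Its negative term dominates the remainder when $p^2\ge C'^2n^{3/2}(\log n)^2$ with $C'$ large enough. $\square$

## D Discussions on other related works

The reduction of data-driven monotone weights to nested partial sums, used in Section B.5, follows the proof of Theorem 1 in Peng, Li and Yang (2023). There the nested models are fixed and the noise is sub-Gaussian. Here the nested spaces are estimated and the raw noise has infinite variance, so their maximal inequality is replaced by (B.10).

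Two tools come from random matrix theory. Lemma 3 adapts the eigenvalue counting argument of Erdős, Schlein and Yau (2009). We sum only over the relevant population coordinates, which makes the bound valid for every $\Sigma$. Lemma 4 is a form of the change-of-variables method for log-gases (Johansson, 1998; Leblé and Serfaty, 2018). The description of the best equivariant estimator in Proposition 2(i) and (iii) is classical invariance theory. The stability of convex minorants under uniform perturbation is familiar from isotonic regression as Marshall's lemma.
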